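\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{teo*}{Theorem}
\theoremstyle{definition}
\newtheorem{definiz}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\newtheorem{remark}[teo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\SF}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\numberwithin{equation}{section}

\begin{document}

\title{Four squares on the torus and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every polynomial which is non-negative on the two-dimensional torus or sphere is the symmetrized function of a quaternion-valued polynomial, that is, a sum of four squares of polynomials.
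In particular every non-negative trigonometric polynomial in two variables has the form $|p|^2+|q|^2$, whatever its degree.
Both coordinate rings have Pythagoras number $4$. Hence a real affine surface with Zariski dense real points can have finite Pythagoras number, which settles a problem left open by Choi, Dai, Lam and Reznick.
The same method shows that every unit vector of trigonometric polynomials in two variables is a column of a unitary matrix of trigonometric polynomials.
Examples show that the statements on squares are sharp.
\end{abstract}
\maketitle

\section{Introduction}

In one complex variable, the theorem of Fej\'er and Riesz writes every non-negative trigonometric polynomial as $|p|^2$, where $p$ is a polynomial. Equivalently, a polynomial which is non-negative on the circle is a sum of two real squares. In two variables, a theorem going back to Hilbert provides four squares, but these are squares of rational functions. The aim of this paper is to show that on the torus and on the sphere the denominators can be removed without using any further square.

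We begin with the notation. Let $\HH$ be the algebra of quaternions with basis $1,i,j,k$, and identify $\C$ with $\R+\R i$. Throughout, $X$ is the torus $\T^2$ or the sphere $\SF^2$, and $A$ is the ring of real polynomial functions on $X$. In both cases
$$
A=\OO[x,y]/(x^2+y^2-r),
$$
where
\begin{itemize}
\item for $X=\T^2$ we take $\OO=\R[\cos\theta,\sin\theta]$ and $r=1$, and we set $w=e^{i\theta}$;
\item for $X=\SF^2$ we take $\OO=\R[t]$ and $r=1-t^2$.
\end{itemize}
The ring $R=A\oplus Ai$ of complex polynomial functions is generated over $\OO[i]$ by $\zeta=x+yi$ and $\bar\zeta=x-yi$, with the single relation $\zeta\bar\zeta=r$. On the torus $R=\C[\zeta^{\pm1},w^{\pm1}]$.

Let $\Lambda=A\otimes_\R\HH=R\oplus Rj$ be the ring of quaternion-valued polynomial functions on $X$. We have $jp=\bar pj$ for $p\in R$.

\begin{definiz}
Given $f=f_0+f_1i+f_2j+f_3k=p+qj\in\Lambda$, its {\sl vector part} is $f_v=f-f_0$, its {\sl conjugate} is $f^c=f_0-f_v$, and its {\sl symmetrized function} is
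$$
f^s=ff^c=f_0^2+f_1^2+f_2^2+f_3^2=p\bar p+q\bar q .
$$
We set $\Lambda_v=\{f\in\Lambda\,:\,f_0=0\}$ and $\Gamma=\{g\in\Lambda\,:\,g^s=1\}$.
\end{definiz}

Since $(fg)^s=f^sg^s$, the set $\Gamma$ is a group and $\Lambda$ has no zero divisors.

The {\sl Pythagoras number} of a commutative ring is the least $n\le\infty$ such that every sum of squares is a sum of $n$ squares. Choi, Dai, Lam and Reznick~\cite{CDLR} proved that it is finite for real affine curves. They also proved that it is infinite for $\R[x,y]$ and for all affine varieties of dimension at least three with Zariski dense real points. The case of general surfaces was left open. Further surfaces with infinite Pythagoras number have been found since (see~\cite{BK}). To our knowledge, no affine surface with Zariski dense real points was known to have a finite one.

Scheiderer~\cite{S2} proved that every non-negative polynomial on a non-singular affine surface with compact real locus is a sum of squares. His theorem does not bound their number. On the torus, Geronimo and Woerdeman~\cite{GW} characterized the positive trigonometric polynomials which are the squared modulus of a single stable polynomial, and Basu~\cite{B} studied factorizations with rational factors. The best general bound that we know is due to Dritschel~\cite{D}: a non-negative trigonometric polynomial of degree $(d_1,d_2)$ is a sum of at most $2d_2$ Hermitian squares. We replace this bound with the optimal constant.

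\begin{teo*}
Let $X$ be $\T^2$ or $\SF^2$. A function $h\in A$ is non-negative on $X$ if and only if $h=f^s$ for some $f\in\Lambda$.
\end{teo*}

Our notation follows the work of Altavilla and de Fabritiis~\cite{AdF} on slice-regular functions. They treat such a function as a quaternion $f_0+f_v$ over the commutative ring of slice-preserving functions. They then write $\exp_*(f_v)=\mu+\nu f_v$, where $\mu$ and $\nu$ depend only on $f_v^s$. Vector parts which do not commute, but whose symmetrized functions are very simple, thus satisfy unexpected identities. Something similar happens for polynomials. The vector $\zeta j$ depends on both variables of $X$, while $(\zeta j)^s=r$ depends on at most one. Its multiples can therefore be completed to elements of $\Gamma$ by factorization in one variable. These elements turn out to be numerous enough to carry out the Euclidean algorithm along the poles that we want to remove.

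The paper is arranged in the following way.

In Section 2 we solve $f^s=dh$, where $d\in\OO$ is an unwanted factor in one variable. The remaining task is to remove $d$. As for the square roots in~\cite{AdF}, we sort its zeroes by type.

In Section 3 we construct elements of $\Gamma$ and use them to remove all the zeroes of $d$ on the torus. On the sphere the same argument removes all but the real zeroes $t=c$ with $|c|\ge1$. These are treated in Section 4.

Section 5 contains the main theorem, a consequence for ternary forms, and the solution of the unitary extension problem in two variables. We close with examples on the sharpness of the results.

Our proofs do not use~\cite{B,D,GW,S2}. The main theorem relies on factorization in one variable and on the following classical fact (see~\cite{L,P}):
\begin{equation}\label{landau}
\text{every non-negative element of $\R(u,v)$ is a sum of four squares in $\R(u,v)$.}
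\end{equation}

\section{Four squares up to a factor in one variable}

Let $F$ be the field of fractions of $\OO$, and set $A_F=A\otimes_\OO F$ and $\Lambda_F=\Lambda\otimes_\OO F$. The ring $A_F$ is a Dedekind domain, since it is the coordinate ring of a smooth affine conic over $F$. Moreover $A_F[i]=F(i)[\zeta^{\pm1}]$ with $\bar\zeta=r\zeta^{-1}$. A unit $\lambda\zeta^n$ of this ring equals its conjugate only if $n=0$ and $\lambda\in F$. Hence the units of $A_F$ are the non-zero elements of $F$.

The first result is in the spirit of Cohn's work on quadratic extensions of skew fields (see~\cite{Co}). We give a direct proof.

\begin{prop}\label{pid}
Every left ideal of $\Lambda_F$ is principal.
\end{prop}

\begin{proof}
The elements $e_{2n}=\zeta^n$ and $e_{2n+1}=\zeta^nj$, for $n\in\Z$, form a basis of $\Lambda_F$ as a left vector space over $F(i)$. If $\lambda\in F(i)$ is non-zero, then $e_l\lambda e_m$ is a non-zero multiple of $e_{l+m}$ when $l$ is even, and of $e_{l-m}$ when $l$ is odd. For $f\ne0$, let $m_-\le m_+$ be the extreme indices occurring in $f$, and call $m_+-m_-$ the width of $f$.

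Let $f$ have minimal width in a non-zero left ideal $I$. Suppose that this width is odd. Then $l=m_-+m_+$ is odd, and $e_lf$ has the same extreme indices as $f$. For a suitable $\lambda\in F(i)$, the non-zero element $(1-\lambda e_l)f$ of $I$ has smaller width, a contradiction. Therefore $m_-$ and $m_+$ have the same parity.

Now let $g\in I$ be non-zero, with top index $m$. Set $l=m-m_+$ if this number is even, and $l=m+m_-$ otherwise; in the second case $l$ is odd. Then $e_lf$ has top index $m$, and its width does not exceed that of $g$. Subtracting a multiple of $e_lf$ from $g$, we obtain either zero or an element of smaller width. By induction $g\in\Lambda_Ff$.
\end{proof}

The next statement is a version of Cassels' theorem~\cite{Ca} for the conic $x^2+y^2=r$.

\begin{prop}\label{generic}
Let $h\in A\setminus\{0\}$ be non-negative on $X$. There exist $f\in\Lambda$ and $d\in\OO\setminus\{0\}$, with $d\geq0$ on $X$, such that $f^s=dh$.
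\end{prop}

\begin{proof}
Let $\pp$ be a maximal ideal of $A_F$, with valuation $v_\pp$ and uniformizer $\varpi$. An element $u$ of a localization of $\Lambda_F$ is invertible exactly when $u^s$ is. By Proposition~\ref{pid} we have $\pp\Lambda_F=\Lambda_F\gamma$ for some $\gamma$. Localizing at each maximal ideal, we see that $\gamma^s$ generates $\pp^2$.

We claim that, if $v_\pp(h)$ is odd, then $\pp$ itself is generated by a symmetrized function. The surface $X$ has a birational parametrization over $\R$. By~\eqref{landau}, $h$ is thus the symmetrized function of a quaternion over the field of fractions of $A$. Multiplying this quaternion by a scalar, we find $g\in\Lambda_F\setminus\pp\Lambda_F$ such that $v_\pp(g^s)$ is odd, and hence positive. Write
$$
\Lambda_Fg+\pp\Lambda_F=\Lambda_F\gamma .
$$
Then $\gamma^s\in\pp$, and $\gamma$ is invertible at every other maximal ideal. Locally at $\pp$ we have $\varpi=u\gamma$. The element $u$ is not invertible there, because $g\notin\pp\Lambda_F$. From $2=v_\pp(u^s)+v_\pp(\gamma^s)$ we get $v_\pp(\gamma^s)=1$, which proves the claim.

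A suitable product $f$ of the elements just found satisfies $f^sA_F=hA_F$. Therefore $f^s=dh$ for some non-zero $d\in F$. After multiplying $f$ by an element of $\OO$, we can assume $f\in\Lambda$ and $d\in\OO$. Finally $d\ge0$ on $X$, because $h>0$ on a dense subset.
\end{proof}

\begin{definiz}
A non-zero $\sigma\in\OO$ is {\sl removable} if, for every $f\in\Lambda$ with $f^s\in\sigma A$, there exists $f'\in\Lambda$ such that $f^s=\sigma\,(f')^s$.
\end{definiz}

\begin{remark}\label{products}
Positive constants are removable, and so are products of removable elements. It is therefore enough to study the elementary factors of $d$.
\end{remark}

\section{Polynomials with symmetrized function equal to one}

The following proposition resembles the formula $\exp_*(f_v)=\mu+\nu f_v$. Completions in one variable of this kind also occur in the construction of polynomial maps between spheres (see~\cite{T}).

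\begin{prop}\label{completion}
Let $\nu\in\OO[i]$. For every sufficiently small $\varepsilon\in\C$ there exists $\alpha\in\OO[i]$ such that
$$
\alpha+\varepsilon\nu\zeta j\in\Gamma .
$$
The same then holds with $\alpha$ multiplied by any complex constant of modulus one.
\end{prop}

\begin{proof}
We have to solve $\alpha\bar\alpha=1-|\varepsilon|^2r\nu\bar\nu$. For $X=\T^2$, the function $r\nu\bar\nu$ is bounded on the circle. For $X=\SF^2$, it is bounded above on the whole real line, since $r\le0$ outside $[-1,1]$. For small $\varepsilon$ the right-hand side is thus a positive trigonometric polynomial in $\theta$, or a positive polynomial in $t$. In both cases it has the form $\alpha\bar\alpha$.
\end{proof}

Any homomorphism $\chi$ from $R$ to a commutative $\C$-algebra induces a ring homomorphism on $\Lambda$, namely
\begin{equation}\label{Phi}
\Phi(p+qj)=\begin{pmatrix}\chi(p)&\chi(q)\\-\chi(\bar q)&\chi(\bar p)\end{pmatrix},
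\qquad \det\Phi(f)=\chi(f^s).
\end{equation}
If $\chi$ is $\C$-linear, the constant elements of $\Gamma$ are mapped onto $SU(2)$. We write $E_{12}(a)$ and $E_{21}(a)$ for the upper and lower unipotent matrices with off-diagonal entry $a$.

For the rest of this section we fix
\begin{equation}\label{delta}
\begin{array}{ll}
\delta=w-a,\quad a\in\C\setminus\{0\}, &\text{if } X=\T^2,\\[2pt]
\delta=t-a,\quad a\in(\C\setminus\R)\cup(-1,1), &\text{if } X=\SF^2 .
\end{array}
\end{equation}
Let $\chi:R\to\C[\xi^{\pm1}]$ be the homomorphism of $\C$-algebras which sends $w$ to $1/\bar a$ (respectively $t$ to $\bar a$), $\zeta$ to $\xi$, and $\bar\zeta$ to $\chi(r)\xi^{-1}$. The constant $\chi(r)$ is non-zero, and $\ker\chi=\bar\delta R$. We have $\chi(\delta)=0$ exactly when $\delta$ vanishes on a circle of $X$, that is, when $|a|=1$ (respectively $a\in(-1,1)$).

\begin{prop}\label{onto}
If $\chi(\delta)\ne0$, then $\Phi(\Gamma)=SL_2(\C[\xi^{\pm1}])$.
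\end{prop}

\begin{proof}
Apply Proposition~\ref{completion} with $\nu=\delta$ and $\varepsilon\ne0$. Since $\chi(\bar\delta)=0$, the group $\Phi(\Gamma)$ contains
$$
\begin{pmatrix}\chi(\alpha)&\varepsilon\chi(\delta)\xi\\0&\chi(\bar\alpha)\end{pmatrix}.
$$
The commutator of this matrix with $\Phi(i)={\rm diag}(i,-i)$ is $E_{12}(\beta\xi)$ for some non-zero $\beta\in\C$. The numbers $\beta$ such that $E_{12}(\beta\xi)\in\Phi(\Gamma)$ form an additive group. This group is stable under rotations, by conjugation with diagonal elements of $SU(2)$. Hence it is the whole of $\C$. In the same way, the choice $\nu=\bar\delta$ gives $E_{21}(\beta\xi^{-1})\in\Phi(\Gamma)$ for every $\beta\in\C$.

These two families generate the group of all matrices
$$
\begin{pmatrix}a_1&a_2\xi\\a_3\xi^{-1}&a_4\end{pmatrix},\qquad a_1,\dots,a_4\in\C,\quad a_1a_4-a_2a_3=1 .
$$
In particular $\Phi(\Gamma)$ contains the diagonal subgroup of $SL_2(\C)$. As it also contains $SU(2)$, it contains $SL_2(\C)$. Consequently it contains
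$$
\begin{pmatrix}0&\xi\\-\xi^{-1}&0\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}
=\begin{pmatrix}\xi&0\\0&\xi^{-1}\end{pmatrix}.
$$
Conjugating $E_{12}(\beta)$ and $E_{12}(\beta\xi)$ by the powers of this matrix, we obtain $E_{12}(\beta\xi^n)$ for every $n\in\Z$. Conjugation by $\Phi(j)$ gives the lower unipotent matrices. Since $\C[\xi^{\pm1}]$ is a Euclidean ring, these matrices generate $SL_2(\C[\xi^{\pm1}])$.
\end{proof}

\begin{cor}\label{complex}
For every $\delta$ as in~\eqref{delta}, the element $\delta\bar\delta$ is removable.
\end{cor}

\begin{proof}
Let $f=p+qj$ satisfy $f^s\in\delta\bar\delta A$.

Suppose that $\chi(\delta)=0$. Then $\delta R=\bar\delta R$, and $p$ and $q$ vanish on a circle of $X$. The Laurent polynomials $\chi(p)$ and $\chi(q)$ thus have infinitely many zeroes, so $p,q\in\delta R$.

Suppose that $\chi(\delta)\ne0$. The matrix $\Phi(f)$ is singular. By the Euclidean algorithm and Proposition~\ref{onto}, there exists $g\in\Gamma$ such that the second row of $\Phi(gf)$ vanishes. We replace $f$ with $gf$, which does not change $f^s$. Then $\bar p,\bar q\in\bar\delta R$, and again $p,q\in\delta R$.

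In both cases $f=\delta f'$ with $f'\in\Lambda$, and $f^s=\delta\bar\delta\,(f')^s$.
\end{proof}

Corollary~\ref{complex} is all that is needed on the torus.

\section{Real zeroes on the sphere}

In this section $X=\SF^2$. We fix a real number $c\ge1$ and set
$$
\sigma=c-t,\qquad \rho=\sqrt{c^2-1},\qquad b=c+\rho,\qquad \delta=(t-b)i+\zeta j .
$$
Then $\delta^c=-\delta$ and $\delta^s=1+b^2-2bt=2b\sigma$.

\begin{remark}\label{criterion}
To prove that $\sigma$ is removable it suffices to find, for every $f\in\Lambda$ with $f^s\in\sigma A$, an element $g\in\Gamma$ such that $\delta gf\in\sigma\Lambda$. Indeed $f'=\delta gf/(\sqrt{2b}\,\sigma)$ then belongs to $\Lambda$ and satisfies $f^s=\sigma\,(f')^s$.
\end{remark}

We first describe the elements of $\Gamma$ which are congruent to $1$ modulo $\sigma$.

\begin{prop}\label{first-order}
For every $v\in\Lambda_v$ there exists $g\in\Gamma$ such that $g\equiv1+\sigma v$ modulo $\sigma^2\Lambda$.
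\end{prop}

\begin{proof}
Let $M\subseteq\Lambda_v\simeq A^3$ be the set of those $v$ for which such a $g$ exists. It is an additive group, and it is stable under $v\mapsto gvg^c$ for every $g\in\Gamma$. The $3\times3$ matrices over $A$ which preserve $M$ form a ring $S$. We claim that $S$ contains every such matrix.

Taking $g$ constant, we get $SO(3)\subset S$. Let $Q_\varphi$ be the rotation by $\varphi$ about a coordinate axis, and let $P$ be the projection onto the orthogonal plane. Then $Q_\varphi+Q_{-\varphi}-2=(2\cos\varphi-2)P$, so $S$ contains all real multiples of $P$. Summing over the three axes, we see that $S$ contains the real scalars. Hence it contains the real span of $SO(3)$, which consists of all real matrices. By multiplying with matrix units, it follows that every entry of a matrix of $S$ belongs to $S$ as a scalar.

Now set $\omega=ti+xj+yk$. As $\omega^s=1$, the function $g=\exp(\pi\omega/4)=(1+\omega)/\sqrt2$ is a polynomial and lies in $\Gamma$. It satisfies
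$$
gvg^c-g^cvg=\omega v-v\omega .
$$
The right-hand side is twice the vector product of $\omega$ and $v$. Its matrix has $2t$, $2x$ and $2y$ among its entries. Thus $S$ contains $A$, and the claim follows.

It remains to find an element of $M$ having a non-zero constant as one of its coordinates. For small $\varepsilon>0$, the quartic polynomial $1-\varepsilon^2(1-t^2)\sigma^2$ is positive on $\R$ and equals $1$ at $c$. Write it as $\alpha\bar\alpha$, where $\alpha(c)=1$ and the roots $z_1,z_2$ of $\alpha$ lie in the upper half-plane. The number
$$
\alpha'(c)=\frac1{c-z_1}+\frac1{c-z_2}
$$
has positive imaginary part. Its real part vanishes, because $(\alpha\bar\alpha)'(c)=0$. So $\alpha'(c)=\lambda i$ with $\lambda>0$. The element $\alpha+\varepsilon\sigma\zeta j$ of $\Gamma$ now shows that $-\lambda i+\varepsilon\zeta j\in M$. Therefore $M=\Lambda_v$.
\end{proof}

As in the patching arguments of algebraic $K$-theory, an element close to $1$ can be conjugated by an element with a pole. If $u,g\in\Lambda$, $u\neq0$ and $g-1\in u^s\Lambda$, then
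\begin{equation}\label{conj}
ugu^{-1}=1+\frac{u(g-1)u^c}{u^s}\in\Lambda .
\end{equation}

\begin{cor}\label{unipotent}
For every $v\in\Lambda_v$ there exists $g\in\Gamma$ such that $g\equiv1+\delta v\delta$ modulo $\sigma\Lambda$.
\end{cor}

\begin{proof}
Choose $g_1\in\Gamma$ with $g_1\equiv1-2b\sigma v$ modulo $\sigma^2\Lambda$. By~\eqref{conj}, the element $g=\delta g_1\delta^{-1}$ has the required property.
\end{proof}

The plane $t=1$ meets the complexified sphere in two conjugate lines. We deal with this case first.

\begin{prop}\label{tangent}
The element $1-t$ is removable.
\end{prop}

\begin{proof}
Here $c=b=1$. Let $\chi:R\to\C[\xi]$ be the $\C$-algebra homomorphism with $\chi(t)=1$, $\chi(\zeta)=\xi$ and $\chi(\bar\zeta)=0$. Its kernel is the ideal $(\sigma,\bar\zeta)$. Define $\Phi$ by~\eqref{Phi}. For $q\in R$ we have
$$
\Phi(\delta)=\begin{pmatrix}0&\xi\\0&0\end{pmatrix},\qquad
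\Phi(1+\delta\,qj\,\delta)=E_{12}(-\xi^2\chi(\bar q)).
$$
By Corollary~\ref{unipotent}, $\Phi(\Gamma)$ contains $E_{12}(e)$ for every $e\in\xi^2\C[\xi]$. Next apply Proposition~\ref{completion} with $\nu=1$, normalizing so that $\alpha(1)=1$. This gives $E_{12}(\varepsilon\xi)\in\Phi(\Gamma)$ for all small $\varepsilon$, hence for all $\varepsilon\in\C$. Thus $\Phi(\Gamma)$ contains $SU(2)$ and all $E_{12}(e)$ with $e\in\xi\C[\xi]$.

These matrices suffice for the Euclidean algorithm on a column $(a_1,a_2)$ with non-zero entries in $\C[\xi]$. If the degrees are equal, an element of $SU(2)$ lowers one of them and does not raise the other. If they differ, we use $\Phi(j)$ to arrange $\deg a_1>\deg a_2$, and then lower $\deg a_1$ by some $E_{12}(e)$ with $e\in\xi\C[\xi]$. Every column can therefore be brought to the form $(a_1,0)$.

If $f^s\in\sigma A$, then $\Phi(f)$ is singular. So there exists $g\in\Gamma$ such that the second row of $\Phi(gf)$ vanishes. Write $gf=p+qj$. Then $\bar p,\bar q\in(\sigma,\bar\zeta)$. Since $\zeta\bar\zeta\in\sigma A$, we obtain
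$$
\delta gf=-\sigma i\,gf+\zeta\bar p\,j-\zeta\bar q\in\sigma\Lambda .
$$
We conclude by Remark~\ref{criterion}.
\end{proof}

Assume from now on that $c>1$. The domain $B=A/\sigma A$ is the coordinate ring of a conic without real points. The Euclidean algorithm has to be supplemented here by further moves (compare the reduction theory in~\cite[Chapter II]{Se}). Set
$$
V=R/\sigma R=B\oplus Bi=\C[\xi^{\pm1}],\qquad \xi=\zeta/\rho,\qquad \bar\xi=-\xi^{-1}.
$$
We now let $\Phi$ denote the homomorphism from $\Lambda$ to ${\rm End}_B(V)$ given by
$$
\Phi(p+qj)\psi=p\psi+q\xi^{-1}\bar\psi .
$$
Its kernel is $\sigma\Lambda$, as one sees by taking $\psi=1$ and $\psi=i$. Moreover $\det\Phi(f)$ is the class of $f^s$ in $B$. For $n=-1,0,1$ consider the groups
$$
G_n=\{\psi\mapsto\alpha\psi+\beta\xi^n\bar\psi\ :\ \alpha,\beta\in\C,\ |\alpha|^2-(-1)^n|\beta|^2=1\}.
$$
The group $G_{-1}\simeq SU(2)$ is the image of the constant elements of $\Gamma$. The group $G_0$ is $SL_2(\R)$ acting on the coordinates of $\psi=a_1+a_2i$, where $a_1,a_2\in B$. Finally $G_1=\kappa G_{-1}\kappa$, where $\kappa\psi=\bar\psi$.

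\begin{prop}\label{moves}
The group $\Phi(\Gamma)$ contains $G_{-1}$, $G_0$, $G_1$, and the maps $(a_1,a_2)\mapsto(a_1+ea_2,a_2)$ for all $e\in B$.
\end{prop}

\begin{proof}
We already know that $G_{-1}\subset\Phi(\Gamma)$. We have
$$
\Phi(\alpha+\varepsilon\zeta j)\psi=\alpha(c)\psi+\varepsilon\rho\bar\psi .
$$
By Proposition~\ref{completion}, $\Phi(\Gamma)$ thus contains a neighbourhood of the identity of $G_0$. As $G_0$ is connected, $G_0\subset\Phi(\Gamma)$.

Let $N$ be the normal subgroup of $\Gamma$ formed by the elements congruent to $1$ modulo $1-t$. Proposition~\ref{completion}, with $\nu=1-t$, $\varepsilon\neq0$ and $\alpha(1)=1$, gives an element of $N$ whose image is a non-central element of $G_0$. Proper normal subgroups of $SL_2(\R)$ and of $SU(2)$ are central. Hence $\Phi(N)$ contains $G_0$. In particular it contains the rotations $\psi\mapsto e^{i\varphi}\psi$, which lie in $G_{-1}$, and therefore it contains $G_{-1}$.

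Set $u=(t-1)i+\zeta j$, so that $u^s=2(1-t)$. By~\eqref{conj} we have $uNu^{-1}\subset\Gamma$. The map $\Phi(u)$ is given by a real matrix with negative determinant $2(1-c)$. It is thus a real multiple of $\kappa g_0$ for some $g_0\in G_0$. It follows that
$$
\Phi(\Gamma)\supset\kappa g_0\Phi(N)g_0^{-1}\kappa=\kappa\Phi(N)\kappa\supset G_1 .
$$

Finally, $D=\Phi(\delta)$ is the real nilpotent matrix given by
$$
D(a_1+a_2i)=\rho(a_1+a_2)(1-i),
$$
and $\Phi(\delta i\delta)=2\rho D$. Applying Corollary~\ref{unipotent} to $v\in Ai$, we get $1+eD\in\Phi(\Gamma)$ for every $e\in B$. Conjugating by a suitable element of $G_0$, we obtain the remaining maps.
\end{proof}

\begin{prop}\label{exterior}
For every $c>1$, the element $c-t$ is removable.
\end{prop}

\begin{proof}
We first show that every non-zero $\psi\in V$ can be moved into $B$ by $\Phi(\Gamma)$. Let $m_-\le m_+$ be the extreme exponents of $\xi$ in $\psi$. We argue by induction on the width $m_+-m_-$.

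Put $n=m_-+m_+$. The maps $\psi\mapsto\xi^{\pm1}\bar\psi$ belong to $G_{\pm1}$, preserve the width, and replace $n$ with $\pm2-n$. So we can assume $|n|\le1$.

If $n=\pm1$, then $\xi^n\bar\psi$ has the same extreme exponents as $\psi$. Choose $\alpha,\beta$ with $|\alpha|^2+|\beta|^2=1$ so that the top coefficient cancels in $\alpha\psi+\beta\xi^n\bar\psi$. This element of $G_n$ lowers the width.

If $n=0$, set $m=m_+$ and write $\psi=a_1+a_2i$ with $a_1,a_2\in B$. The ring $B$ consists of the Laurent polynomials $\sum\lambda_l\xi^l$ with $\lambda_{-l}=(-1)^l\bar\lambda_l$. By the degree of such an element we mean its top exponent. Both $a_1$ and $a_2$ have degree at most $m$. Let $s_1,s_2\in\C$ be their coefficients of $\xi^m$. There are two cases.
\begin{enumerate}[(i)]
\item The numbers $s_1,s_2$ are linearly independent over $\R$. The group $G_0=SL_2(\R)$ acts transitively on each half-plane, so we can arrange $s_2=\pm is_1$. The coefficients of $\xi^m$ and $\xi^{-m}$ in $\psi$ are $s_1+is_2$ and $(-1)^m(\bar s_1+i\bar s_2)$. One of them now vanishes, so the width has decreased.
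\item The numbers $s_1,s_2$ are linearly dependent over $\R$. Using $G_0$ we arrange $s_2=0$. If $a_2=0$, we are done. Otherwise $l=m-\deg a_2\ge1$, and $B$ contains elements of degree $l$ with any prescribed non-zero top coefficient. So there is $e\in B$ such that $a_1+ea_2$ has degree less than $m$. By Proposition~\ref{moves} we can replace $a_1$ with $a_1+ea_2$, which lowers the width.
\end{enumerate}
This completes the induction.

Now let $f^s\in\sigma A$. If $\Phi(f)=0$, then $f\in\sigma\Lambda$ and Remark~\ref{criterion} applies with $g=1$. Otherwise choose a non-zero $\psi$ in the image of $\Phi(f)$. By the above, followed by a rotation, there exists $g\in\Gamma$ such that $\Phi(g)\psi\in B(1-i)=\ker D$. Since $\det\Phi(gf)=0$ and $B$ is a domain, the whole image of $\Phi(gf)$ lies in $\ker D$. Thus $\Phi(\delta gf)=0$, that is, $\delta gf\in\sigma\Lambda$. We conclude by Remark~\ref{criterion}.
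\end{proof}

\section{Non-negative polynomials as symmetrized functions}

We can now prove the theorem stated in the Introduction.

\begin{teo}\label{main}
Let $X$ be $\T^2$ or $\SF^2$, and let $h\in A$. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item $h$ is non-negative on $X$;
\item $h=f^s$ for some $f\in\Lambda$;
\item $h=|p|^2+|q|^2$ for some $p,q\in R$;
\item $h$ is a sum of four squares in $A$.
\end{enumerate}
\end{teo}

\begin{proof}
Conditions (ii), (iii) and (iv) are equivalent by definition, and they imply (i). Assume (i), with $h\ne0$, and write $f^s=dh$ as in Proposition~\ref{generic}. It is enough to show that $d$ is removable.

On the torus, the theorem of Fej\'er and Riesz writes $d$ as a positive constant times a product of factors $\delta\bar\delta$, with $\delta$ as in~\eqref{delta}. These factors are removable by Corollary~\ref{complex}.

On the sphere, $d\in\R[t]$ is non-negative on $[-1,1]$, so its roots in $(-1,1)$ have even multiplicity. Hence $d$ is a positive constant times a product of factors $\delta\bar\delta$ as above and of factors $c-t$ and $c+t$ with $c\ge1$. The factors $c-t$ are removable by Propositions~\ref{tangent} and~\ref{exterior}. So are the factors $c+t$, by the symmetry $t\mapsto-t$.

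In both cases $d$ is removable by Remark~\ref{products}.
\end{proof}

Scheiderer~\cite{S2} proved that a non-negative ternary form becomes a sum of squares after multiplication by a power of $t^2+x^2+y^2$. We can now bound the number of squares.

\begin{cor}
Let $H\in\R[t,x,y]$ be a non-negative form. For all large $n$, the form $(t^2+x^2+y^2)^nH$ is a sum of eight squares of forms.
\end{cor}

\begin{proof}
Write $H=f^s$ on the sphere, and split $f=f_++f_-$ into its even and odd parts. Since $H$ is even, we have $H=f_+^s+(\omega f_-)^s$ on the sphere, where $\omega=ti+xj+yk$. The functions $f_+$ and $\omega f_-$ are even. They are thus restrictions of quaternion-valued forms of one and the same degree, which we may take as large as we like. This proves the statement for some $n$. Multiplying both forms by $\omega$ replaces $n$ with $n+1$.
\end{proof}

Proposition~\ref{onto} has a second application. In the construction of compactly supported orthonormal wavelets, one has to complete a unit vector of trigonometric polynomials to a unitary matrix of trigonometric polynomials. This is always possible in one variable (see~\cite{LLS}). In several variables it is a long-standing question (see~\cite{KPS}). We answer it in two variables, for complex coefficients. Below, $^*$ denotes the conjugate transpose.

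\begin{teo}\label{extension}
Let $X=\T^2$, and let $f\in R^n$ be a column with $f^*f=1$. Then $f$ is the first column of a matrix $U$ over $R$ with $U^*U=1$.
\end{teo}

\begin{proof}
We first run the algorithm of the one-variable case over $K=\C(w)$. Notice that $v^*v\ne0$ for every non-zero $v\in K^n$. Write $f=\sum_{m=m_-}^{m_+}v_m\zeta^m$, where $v_m\in K^n$ and $v_{m_\pm}\neq0$. If $m_-<m_+$, then $v_{m_-}^*v_{m_+}=0$. Let $P$ be the orthogonal projection onto $Kv_{m_+}$. The unitary matrix $1-P+\zeta^{-1}P$ then lowers $m_+-m_-$. After finitely many steps we reach a unit vector of $K^n$ times a power of $\zeta$, and such a vector can be completed by Witt's theorem. So there is a unitary matrix $(f,U')$ over $K[\zeta^{\pm1}]$.

The module $f^\perp\subset R^n$ is a direct summand. It is free, because finitely generated projective modules over a Laurent polynomial ring with coefficients in a field are free (see~\cite{Sw}). Let the columns of $Y$ be a basis of $f^\perp$. Then $(f,Y)$ is invertible over $R$, and hence so is $H=Y^*Y$. The square matrix $W=U'^*Y$ over $K[\zeta^{\pm1}]$ satisfies $W^*W=H$. Clearing denominators, we obtain a square matrix $W$ over $R$ with $W^*W=dH$, where $d$ is a product of factors $\delta\bar\delta$ as in~\eqref{delta}.

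We remove one such factor, with $\chi$ as in Section 3. If $\chi(\delta)=0$, then $W$ vanishes on a circle of $X$, and we divide it by $\delta$.

Suppose that $\chi(\delta)\ne0$. For $p+qj\in\Gamma$, the matrix $\left(\begin{smallmatrix}p&q\\-\bar q&\bar p\end{smallmatrix}\right)$ is unitary over $R$. By Proposition~\ref{onto}, every elementary row operation on $\chi(W)$ is therefore induced by multiplying $W$ on the left by a unitary matrix over $R$. So we can assume that the first $l$ rows of $\chi(W)$ are linearly independent and that the others vanish. Since $\chi(W^*)\chi(W)=0$, the first $l$ columns of $\chi(W^*)$ vanish. Thus the first $l$ rows of $W$ are divisible by $\delta$, and the others by $\bar\delta$. Performing these divisions divides $W^*W$ by $\delta\bar\delta$.

In the end we get a square matrix $W$ over $R$ with $W^*W=H$. It is invertible over $R$, and $U=(f,YW^{-1})$ is the required matrix.
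\end{proof}

Our proof of Theorem~\ref{extension} does not cover three or more variables. The following examples show the limits of Theorem~\ref{main}.

\begin{example}
The number four cannot be lowered. The field of fractions of $A$ is isomorphic to $\R(u,v)$. In this field the non-negative polynomial $1+u^4v^2+u^2v^4-3u^2v^2$ is not a sum of three squares (see~\cite{CEP}). Multiplying it by the square of a suitable element of $A$, we get a non-negative $h\in A$ which is not a sum of three squares. Hence \emph{the Pythagoras numbers of $\R[\T^2]$ and of $\R[\SF^2]$ are both equal to $4$}. In particular, a single Hermitian square does not suffice in condition (iii).
\end{example}

\begin{example}
The theorem fails for the plane, since $\R[x,y]$ has infinite Pythagoras number (see~\cite{CDLR}). Our method stops at Proposition~\ref{completion}: a polynomial map $g:\R^2\to\HH$ with $g^s=1$ is bounded, hence constant. The theorem also fails for $\T^n$ and $\SF^n$ with $n\ge3$, even if four is replaced by any other number, because these rings too have infinite Pythagoras number (see~\cite{CDLR}).
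\end{example}

\begin{example}
The degree of $f$ cannot be bounded in terms of the degree of $h$ alone. Indeed, on a compact surface no such bound exists even if arbitrarily many squares are allowed (see~\cite{S1}). In our proof this is reflected in Proposition~\ref{onto}. The number of elements of Proposition~\ref{completion} needed to produce a given matrix depends on that matrix and on the position of the zero $a$.
\end{example}

\end{document}
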